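\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tw}{tw}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rotation Numbers and Circle Actions]{Rotation Numbers and Circle Actions for Tight Contact Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper uses the rotation numbers of Legendrian curves to construct actions of $3$-manifold groups on the circle. Let $\xi$ be a universally tight contact structure on a closed hyperbolic $3$-manifold $M$. Suppose that the twisting of Legendrian representatives of a closed geodesic, measured in the associated cyclic cover, is at most linear in its length. We show that $\pi_1(M)$ then acts faithfully on the circle with Euler class $e(\xi)$. We verify these hypotheses whenever some finite cover of $(M,\xi)$ is one end of a symplectic cylinder with two weakly convex ends. This extends Thurston's circle actions from taut foliations to a class of contact structures which is defined without foliations and is closed under finite quotients. In particular, if $M$ is a hyperbolic integer homology sphere and $M\times[0,1]$ has a symplectic form with convex boundary, then $\pi_1(M)$ is left-orderable.
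\end{abstract}

\maketitle

\section{Introduction}

The rotation number of a Legendrian knot and the Euler class of the ambient contact structure measure the same obstruction. Durst, Kegel, and Licata \cite{DKL} compute rotation numbers from projections in an open book, and they obtain the Euler class by comparing different Seifert surfaces. For a tight contact structure $\xi$, this class satisfies $|\langle e(\xi),S\rangle|\leq-\chi(S)$ on closed connected oriented surfaces of positive genus \cite{El92}.Taut foliations obey the same inequality, and for them it has a dynamical explanation. By a theorem of Thurston, the fundamental group of an atoroidal manifold with a cooriented taut foliation acts faithfully on a circle \cite{CD03}. The action and the foliation have the same Euler class \cite{BH19}, so the inequality is a case of the Milnor--Wood inequality. Circle actions also arise from pseudo-Anosov and quasigeodesic flows \cite{CD03, Ca06}, and \cite{Ya26} surveys the problem of realizing Euler classes by such structures. All of these actions are built from leaves or orbits. The purpose of this paper is to build one directly from a contact structure, using rotation numbers.

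Throughout, $M$ is a closed oriented hyperbolic $3$-manifold, $G=\pi_1(M)$ acts on $\HH$ by deck transformations, and $\xi$ is a cooriented positive contact structure on $M$. We also write $\xi$ for its lifts. It is \textit{universally tight} if it is tight on $\HH$. For $g\neq1$ in $G$, the cover $M_g=\HH/\langle g\rangle$ is an open solid torus containing one closed geodesic, of length $\ell(g)$. A \textit{Legendrian core} of $M_g$ is a Legendrian knot $\Lambda$ smoothly isotopic to this geodesic. Its \textit{twisting} $\tw(\Lambda)\in\R$ compares the contact framing with parallel transport, and it plays the role of the Thurston--Bennequin number.

\begin{defn}
The contact structure $\xi$ has \textit{linear twisting} if there is a constant $C$ such that $\tw(\Lambda)\leq C\ell(g)$ for every $g\neq 1$ and every Legendrian core $\Lambda$ of $M_g$.
\end{defn}

\begin{theorem}\label{thm:main}
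Suppose that $\xi$ is universally tight and has linear twisting. Then $G$ acts faithfully on the circle by orientation-preserving homeomorphisms, with Euler class $e(\xi)\in H^2(M;\Z)=H^2(G;\Z)$.
\end{theorem}

Tightness alone would not suffice. The Weeks manifold carries tight contact structures \cite{St08}, but its fundamental group has no faithful action on the circle \cite{CD03}.

Our second result gives a symplectic criterion for the hypotheses. Call $\xi$ \textit{cylindrical} if some symplectic form on $M\times[0,1]$ weakly fills $\xi$ on $M\times\{1\}$ together with some contact structure on $M\times\{0\}$. The form need not be related to the product structure in any way. Call $\xi$ \textit{virtually cylindrical} if its lift to some finite cover is cylindrical.

\begin{theorem}\label{thm:cyl}
A virtually cylindrical contact structure is universally tight and has linear twisting. Consequently, it has the Euler class of a faithful action of $G$ on the circle.
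\end{theorem}

The contact structures approximating a cooriented taut foliation are cylindrical \cite{ET98, Bo16, KR17}. Theorem~\ref{thm:cyl} therefore gives a new proof that such a foliation on a hyperbolic manifold has the Euler class of a faithful circle action. It goes further in two directions. First, no foliation is needed.

\begin{corollary}\label{cor:LO}
Suppose that $M\times[0,1]$ has a symplectic form with weakly convex boundary. Then $G$ acts faithfully on the circle. If the contact structure $\xi$ on $M\times\{1\}$ has $e(\xi)=0$, and in particular if $M$ is an integer homology sphere, then $G$ is left-orderable.
\end{corollary}

Ozsv\'ath and Szab\'o showed that such a manifold is not an L-space \cite{OS04}, so the conjecture of Boyer, Gordon, and Watson \cite{BGW13} predicts that $G$ is left-orderable. Corollary~\ref{cor:LO} confirms the prediction for homology spheres. The closest earlier result that we know is due to Massoni \cite{Ma24}. He constructs a taut foliation, and hence a circle action, from a positive and a negative contact structure satisfying pointwise conditions, including transversality to a common volume-preserving flow. To our knowledge, it is open whether an arbitrary symplectic cylinder gives rise to a taut foliation.

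Second, a foliation on a finite cover is enough.

\begin{corollary}\label{cor:virt}
Suppose that the lift of $\xi$ to a finite cover is isotopic to an Eliashberg--Thurston approximation of a cooriented taut foliation. Then $G$ acts faithfully on the circle with Euler class $e(\xi)$. In particular, no contact structure on the Weeks manifold has such a lift.
\end{corollary}

The foliation here need not be invariant under deck transformations, so Thurston's theorem only supplies an action of a subgroup of finite index.

The proof of Theorem~\ref{thm:main} has two parts. In Section~\ref{sec:ball} we show that Legendrian rays leaving a tight ball have a cyclic order, which is determined by the rotation numbers of the most twisted arcs joining them. Enlarging the ball can change this order only by increasing the twisting of one of the arcs. In Section~\ref{sec:action} we take the rays along lifts of a Legendrian core whose twisting per unit length is almost as large as possible. There is then little room for further increase, so the order is constant over a long range of radii, and this makes it invariant. Theorem~\ref{thm:cyl} is proved in Section~\ref{sec:cyl}. The monotonicity used here was suggested by Mathews's partial order on the dividing sets in a tight ball \cite{Ma10}, and the use of nearly optimal periodic lines is borrowed from ergodic optimization.

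\begin{remark}
We expect the conclusion of Theorem~\ref{thm:main} to hold for every universally tight $\xi$, but we have not proved this. We know neither an example without linear twisting nor an argument excluding one. The obvious attempt is to close a long twisted arc into an unknot and apply the Bennequin inequality. It fails because the return path has to avoid a ball whose circumference is exponential in its radius. Theorem~\ref{thm:cyl} and the two corollaries do not depend on this question.
\end{remark}

\section{Background and conventions}\label{sec:back}

Let $K\subset M_g$ be a framed knot isotopic to the closed geodesic. An isotopy carries the framing to a normal vector field along the geodesic. We define $\tw(K)$ to be the number of right-handed turns this field makes relative to parallel transport. This is a real number, since parallel transport need not close up. It does not depend on the orientation of $K$. It is also independent of the isotopy, as one sees by embedding $M_g$ in $S^3$ and using linking numbers. Legendrian curves always carry the contact framing.

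We use three facts about tight contact structures; see also \cite{Ge08}.
\begin{enumerate}
\item[(T1)] A Legendrian unknot satisfies $\tb+|\rot|\leq-1$ \cite{El92}.
\item[(T2)] A generic sphere is convex, with a Morse--Smale characteristic foliation that has no closed leaves, and its dividing set is connected. Any two $\R$-invariant contact structures on $S^2\times\R$ with connected dividing set are related by an $\R$-equivariant contactomorphism preserving coorientations \cite{Gi91}.
\item[(T3)] A contactomorphism between the germs of two tight balls along their boundaries extends over the balls \cite{El92}.
\end{enumerate}

An element $a\neq 1$ of $G$ is \textit{primitive} if it is not a proper power. In that case $\langle a\rangle$ is the stabilizer of its axis $A$, so all translates $gA$ are oriented in a $G$-invariant way. Distinct translates have no ideal endpoint in common. Since $A$ covers a closed geodesic, they also have the following property.
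\begin{enumerate}
\item[(H)] The intersection of the $1$-neighborhoods of two distinct translates of $A$ has diameter bounded by a constant depending only on $a$.
\end{enumerate}

A \textit{circular order} on $G$ is a cyclic order $c$ on the set $G$ which is invariant under left multiplication. Put $f_c(g,h)=0$ if $g=1$, if $h=1$, or if $(1,g,gh)$ is a positively ordered triple of distinct elements. Put $f_c(g,h)=1$ otherwise. The product
\[(g,m)(h,n)=\big(gh,\,m+n+f_c(g,h)\big)\]
makes $G\times\Z$ a central extension $G_c$ of $G$. A countable group with a circular order $c$ acts faithfully on the circle, and the action may be chosen so that its Euler class is the class of $G_c$ \cite{Gh01, Ca04}.

The contact structure also determines a central extension. Let $E$ be the universal cover of the bundle of directions in $\xi$ over $\HH$. Thus $E$ is a bundle with fiber $\R$, and its deck group is generated by the positive full turn $\zeta$. The lifts to $E$ of the elements of $G$ form a group $\widetilde G$, and
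\[1\to\langle\zeta\rangle\to\widetilde G\to G\to1\]
is a central extension. Since $\widetilde G$ is the fundamental group of the circle bundle of $\xi$ over $M$, its class is $\pm e(\xi)$. The sign is immaterial, because reflecting the circle reverses the Euler class of an action.

\section{Rotation numbers in a ball}\label{sec:ball}

In this section we assume only that $\xi$ is tight on $\HH$. Fix disjoint, properly embedded Legendrian rays $r_1,\dots,r_m\subset\HH$, oriented towards infinity.

\begin{defn}
A smoothly embedded closed ball $B$ is \textit{adapted} to the rays if it contains their initial points in its interior, each ray meets $\partial B$ once and transversely, and $\HH\setminus\operatorname{int}B$ is diffeomorphic to $S^2\times[0,\infty)$ in such a way that the rays become vertical.

For $i\neq j$, a \textit{connection from $r_i$ to $r_j$ in $B$} is an oriented, properly embedded Legendrian line which comes in along $r_i$, leaves along $r_j$, agrees with these rays outside a compact subset of $\operatorname{int}B$, and meets $B$ in a boundary-parallel arc.
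\end{defn}

The last condition says that the complement of the line in $\HH$ has fundamental group $\Z$. Hence a connection in $B$ is also a connection in every larger adapted ball. Connections exist by Legendrian approximation.

Two connections $\Lambda,\Lambda'$ from $r_i$ to $r_j$ in $B$ are related by a smooth isotopy supported in $B$. Comparing their contact framings gives an integer $t(\Lambda',\Lambda)$. If both are closed up by the same Legendrian arc outside $B$, this integer is the difference of the resulting Thurston--Bennequin numbers. It is therefore independent of the isotopy and of $B$. We call a connection $\Lambda$ \textit{maximal in $B$} if $t(\Lambda',\Lambda)\leq0$ for every such $\Lambda'$ in $B$.

It is convenient to record rotation numbers without trivializing $\xi$. A \textit{phase} of $r_i$ is a lift to $E$ of its field of tangent directions. The phases of one ray form an orbit of $\langle\zeta\rangle$, and they depend only on the end of the ray. A connection $\Lambda$ from $r_i$ to $r_j$ carries a phase $\phi$ of $r_i$ to a phase $\Lambda\phi$ of $r_j$, as follows. Add a positive half turn to $\phi$, so that it lifts the tangent direction of $\Lambda$, and continue this lift along $\Lambda$. The construction commutes with the action of $\widetilde G$.

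\begin{proposition}\label{prop:ball}
Every adapted ball is arbitrarily $C^\infty$-close to an adapted ball $C$ with the following properties.
\begin{enumerate}
\item Any two of the rays have a maximal connection in $C$.
\item There is an injective real-valued function $\theta$ on the set of all phases, with $\theta(\zeta\phi)=\theta(\phi)+2\pi$, such that
\[\theta(\phi)<\theta(\Lambda\phi)<\theta(\phi)+2\pi\]
for every maximal connection $\Lambda$ in $C$ and every phase $\phi$ of the ray along which $\Lambda$ comes in.
\end{enumerate}
\end{proposition}

\begin{proof}
We first put the ball and the rays in a standard form. The rays are Legendrian and transverse to the boundary sphere, so they cross it at nonsingular points $p_i$ of the characteristic foliation. Perturb the ball to a ball $C$ whose boundary is as in (T2), and such that the $p_i$ lie on distinct leaves, none of which is a separatrix. Each of these leaves runs from a source to a sink and crosses the dividing set once. By sliding the dividing set along the leaves, we may assume that it contains all the $p_i$.

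Whether a contact vector field is transverse to $\partial C$ depends only on the restriction $u$ of its Hamiltonian to $\partial C$, and the dividing set is $u^{-1}(0)$. Since $u(p_i)=0$, we may extend $u$ to a Hamiltonian which vanishes on the rays near $\partial C$. Its contact vector field $v$ points out of $C$ and is tangent to the rays near $\partial C$.

Now consider $\R^3$ with the contact form $\alpha=dz+x\,dy-y\,dx$ and the contact vector field $v_0=x\partial_x+y\partial_y+2z\partial_z$. The flow of $v_0$ identifies $\R^3\setminus\{0\}$ with $S^2\times\R$, and the dividing set is cut out by $\alpha(v_0)=2z=0$. By (T2) and (T3), a neighborhood of $C$ has a coorientation-preserving contact embedding in $\R^3$ which takes $v$ to $v_0$ near $\partial C$. We identify $C$ with its image. Then $C$ is star-shaped with respect to $v_0$, and near $\partial C$ the rays lie on distinct half-lines from the origin in the plane $z=0$.

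Projection to the $xy$-plane trivializes $\xi$ over $C$. A phase $\phi$ of $r_i$ thus becomes a real number $\theta(\phi)$ lifting the angle of the corresponding half-line. The function $\theta$ is injective and satisfies $\theta(\zeta\phi)=\theta(\phi)+2\pi$.

Fix $i\neq j$. Travel from $p_i$ to the origin and then to $p_j$ along the two half-lines. In the $xy$-projection, round the corner at the origin, and correct the area this cuts off by a $C^1$-small change along one of the half-lines. The Legendrian lift is a boundary-parallel arc in $C$, so it defines a connection $V$. Its projection is embedded and turns through a total angle in $(-\pi,\pi)$. After adding the initial half turn, we find that
\begin{equation}\label{eq:V}
\theta(\phi)<\theta(V\phi)<\theta(\phi)+2\pi.
\end{equation}

Close up $V\cap C$ in the model $\R^3$ as follows. Continue both ends along their half-lines until they are beyond the projection of $C$. Then let their projections cross once and close up, forming a figure eight whose lobes have equal area. The result is a Legendrian unknot with one crossing in its Lagrangian projection. Its Thurston--Bennequin number is the writhe, which is $-1$ by (T1), and its rotation number is $0$.

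Closing up any other connection $\Lambda$ from $r_i$ to $r_j$ in $C$ by the same outer arc also gives an unknot, with $\tb=-1+t(\Lambda,V)$. By (T1), $V$ is maximal. If $\Lambda$ is maximal as well, then its closure has $\tb=-1$, and so it has $\rot=0$, again by (T1). Therefore $\Lambda$ and $V$ turn through the same angle in $C$. This means that $\Lambda\phi=V\phi$, and the result follows from (\ref{eq:V}).
\end{proof}

Property (2) shows that the order of the phases is determined by the maximal connections. Specifically, let $\phi$ and $\psi$ be phases of distinct rays, and let $\Lambda$ be any maximal connection in $C$ from the first ray to the second. Then
\begin{equation}\label{eq:order}
\theta(\phi)<\theta(\psi)\quad\Longleftrightarrow\quad\psi=\zeta^n\Lambda\phi\ \text{ for some } n\geq0.
\end{equation}

\section{Constructing the circle action}\label{sec:action}

In this section we prove Theorem~\ref{thm:main}, so we assume that $\xi$ is universally tight and has linear twisting. The main step is to order arbitrarily large subsets of $\widetilde G$.

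\begin{proposition}\label{prop:finite}
Let $F\subset G$ be a finite set containing $1$, and let $\widetilde F$ be its preimage in $\widetilde G$. There is an injective function $\theta\colon\widetilde F\to\R$ with $\theta(\zeta x)=\theta(x)+2\pi$ such that
\[\theta(x)<\theta(y)\quad\Longleftrightarrow\quad\theta(kx)<\theta(ky)\]
whenever $k$, $x$, $y$, $kx$, and $ky$ all lie in $\widetilde F$.
\end{proposition}

\subsection{The Euler class}

We first explain how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Exhaust $G$ by finite sets $F_n$ containing $1$, and let $\theta_n$ be the functions given by Proposition~\ref{prop:finite}. Reducing $\theta_n$ modulo $2\pi$ embeds $F_n$ in a circle and so defines a cyclic order $c_n$ on $F_n$. Left multiplication by $k\in F_n$ preserves the order of any triple in $F_n$ whose image also lies in $F_n$. After passing to a subsequence, the $c_n$ are eventually constant on each triple. Their limit is a circular order $c$ on $G$.

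It remains to identify $G_c$ with $\widetilde G$. Order $\widetilde F_n$ by $\theta_n$. For $g\in F_n$, let $s_n(g)$ be the lift of $g$ with $1\leq s_n(g)<\zeta$. If $g,h,gh\in F_n$, then left multiplication by $s_n(g)$ turns the inequality $1\leq s_n(h)<\zeta$ into
\[s_n(g)\leq s_n(g)s_n(h)<\zeta s_n(g).\]
Hence $s_n(g)s_n(h)$ equals $s_n(gh)$ if $s_n(gh)\geq s_n(g)$, and it equals $\zeta s_n(gh)$ otherwise. In other words,
\begin{equation}\label{eq:cocycle}
s_n(g)s_n(h)=\zeta^{f_{c_n}(g,h)}s_n(gh).
\end{equation}

Choose a finite presentation of $G$ whose relators are positive words in the generators. Take $n$ so large that $F_n$ contains the generators and the initial subwords of the relators, and that $f_{c_n}(g,h)=f_c(g,h)$ whenever $g$ is such a subword and $h$ is the next letter. By (\ref{eq:cocycle}), each relator gives the same power of the central generator whether it is evaluated on the lifts $s_n(h)\in\widetilde G$ or on the lifts $(h,0)\in G_c$. These powers determine a central extension by $\Z$, so $G_c$ and $\widetilde G$ are isomorphic extensions. The facts recalled in Section~\ref{sec:back} now give the action.
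\end{proof}

\subsection{An equivariant family of balls}

Define
\[\lambda=\sup\big\{\tw(\Lambda)/\ell(g)\ :\ g\text{ is primitive and }\Lambda\text{ is a Legendrian core of }M_g\big\}.\]
Linear twisting says that $\lambda$ is finite. Given $\epsilon>0$, choose a primitive element $a$ and a Legendrian core of $M_a$ whose twisting $\tau$ satisfies
\begin{equation}\label{eq:eps}
\tau\geq(\lambda-\epsilon)\ell(a).
\end{equation}
Let $A$ be the axis of $a$ and let $L\subset\HH$ be the preimage of the core. This is an $a$-invariant Legendrian line, which we orient in the direction of translation. Our rays will be ends of translates of $L$.

The line $L$ may be very far from straight, so round balls need not be adapted to these rays. We must correct this in a way that does not spoil the relation between balls with nearby centers. The point of the next lemma is that the constant in (2) does not depend on $L$.

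\begin{lemma}\label{lem:balls}
For each $K\geq 0$ there are closed balls $B(p,R)$, for $p\in\HH$ and $R>0$, with the following properties.
\begin{enumerate}
\item We have $gB(p,R)=B(gp,R)$ for $g\in G$, and $B(p,R)\subset\operatorname{int}B(p,R')$ for $R<R'$. Every point of $B(p,R)$ is within distance $R+O(1)$ of $p$.
\item If $d(p,q)\leq K$, then $B(p,R)\subset B(q,R+K+1)$.
\item Fix finitely many distinct ends of translates of $L$, and a bounded set of centers $p$. The ends contain disjoint rays to which $B(p,R)$ is adapted for all these $p$ and all sufficiently large $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift a compactly supported isotopy of $M_a$ to obtain an $a$-equivariant isotopy $\Psi^s$ of $\HH$, $0\leq s\leq1$, with $\Psi^0=\mathrm{id}$ and $\Psi^1(L)=A$. Choose $D$ so that $L$ and the support of the isotopy lie in the interior of the $D$-neighborhood $N(A)$ of $A$. Each translate $A'=gA$ has a corresponding neighborhood $N(A')$ and isotopy $\Psi^s_{A'}=g\Psi^sg^{-1}$. These are well defined because $a$ is primitive. Let $\delta_{A'}(p,x)$ be the distance between the nearest-point projections of $p$ and $x$ to $A'$. This function is $1$-Lipschitz in each variable.

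We claim that there is an $s_0$ such that, for each $p$, the sets
\[N_p(A')=\{x\in N(A'):\delta_{A'}(p,x)\geq s_0\}\]
are pairwise disjoint. There is a constant $b$, depending only on $D$, with the following property: if $x\in N_p(A')$, then the points of the geodesic $[p,x]$ whose distance from $x$ lies between $b$ and $s_0-b$ are within distance $1$ of $A'$. For large $s_0$, property (H) shows that this can happen for only one translate $A'$. The claim follows.

Choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ which vanishes on $[0,s_0+K+1]$, equals $1$ near infinity, and has very small derivative. Define
\[\Theta_p(x)=\Psi_{A'}^{\chi(\delta_{A'}(p,x))}(x)\qquad\text{for }x\in N_p(A'),\]
and let $\Theta_p$ be the identity elsewhere. This map is smooth, and $\Theta_{gp}=g\Theta_pg^{-1}$. The maps $\Psi^s$ and their inverses have uniformly bounded derivatives, as do the paths $s\mapsto\Psi^s(x)$. So $\Theta_p$ is a local diffeomorphism if $\sup|\chi'|$ is small enough. It moves points a bounded distance, so it is proper, and hence it is a diffeomorphism of $\HH$.

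Suppose that $d(p,q)\leq K$. If either $\Theta_p$ or $\Theta_q$ moves $x$, then $x\in N_p(A')\cap N_q(A')$ for some $A'$. The points $\Theta_p(x)$ and $\Theta_q(x)$ are then images of $x$ under the same isotopy, at times differing by at most $K\sup|\chi'|$. By making $\chi'$ smaller still, we arrange that $d(\Theta_p(x),\Theta_q(x))\leq1$ for all $x$.

Now set
\[B(p,R)=\{x:d(p,\Theta_p(x))\leq R\}.\]
Properties (1) and (2) follow at once. For (3), note that $\Theta_p$ carries each end of $gL$ onto an end of $gA$, beyond a point which may be chosen uniformly for $p$ in a bounded set. Distinct ends of translates of $A$ are eventually disjoint, and they cross every sufficiently large sphere about $p$ once and transversely. Large round balls are therefore adapted to them, and (3) follows by applying $\Theta_p^{-1}$.
\end{proof}

\subsection{Bounding the gain in twisting}

The next lemma is the only place where we use the choice (\ref{eq:eps}). It says that connections between ends of translates of $L$ gain twisting slowly as the ball grows. Otherwise, they could be closed up into Legendrian cores that violate the definition of $\lambda$.

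\begin{lemma}\label{lem:gain}
Fix $p\in\HH$ and a connection $\Lambda^0$ between the positive ends of two distinct translates of $L$. For all large $R$, every connection $\Lambda$ between the same ends in $B(p,R)$ satisfies
\[t(\Lambda,\Lambda^0)\leq2\epsilon R+O(1),\]
where the error is independent of $R$ and $\Lambda$.
\end{lemma}

\begin{proof}
After translating, we may assume that $\Lambda^0$ runs from the positive end of $L$ to the positive end of $uL$, where $u\notin\langle a\rangle$. Also fix a connection $\Lambda^1$ from the negative end of $L$ to the negative end of $uL$. For large $n$, put
\[w=ua^nua^{-n}.\]
Below, $O(1)$ denotes a quantity bounded independently of $n$.

\smallskip
\textit{Step 1: A periodic line.} The line $\Lambda^0$ leaves along $uL$ in the positive direction, and $ua^n\Lambda^1$ comes in along $ua^nL=uL$ in the positive direction. The latter leaves along $ua^nuL=wL$ in the negative direction, which is how $w\Lambda^0$ comes in. Splicing these lines along their common segments, and repeating periodically, we obtain a $w$-invariant Legendrian line $L_n$. Each period of $L_n$ consists of two \textit{junctions}, which are translates of fixed compact arcs, and two \textit{stretches}. The stretches follow translates of $L$ for $n+O(1)$ periods of $a$, one forwards and one backwards.

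At each junction, the two adjacent stretches head towards distinct ideal points. The usual estimates for broken geodesics in $\HH$ therefore apply when $n$ is large. They show that $L_n$ is embedded and stays a bounded distance from the axis $A_w$ of $w$, and that
\begin{equation}\label{eq:len}
\ell(w)=2n\ell(a)+O(1).
\end{equation}
Along each stretch, the distance between $A_w$ and the corresponding translate of $A$ decays exponentially with the distance from the two junctions. Near a junction, $A_w$ converges as $n\to\infty$ to the geodesic joining the two ideal points.

\smallskip
\textit{Step 2: The line $L_n$ covers a Legendrian core of $M_w$ with twisting $2n\tau+O(1)$.} Apply the isotopies $\Psi^s_{A'}$ along the stretches, cutting them off in a fixed way near the junctions. The stretches become geodesic segments. Along each of them, the framing makes $n\tau+O(1)$ turns relative to parallel transport.

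The lines $\Lambda^0$ and $\Lambda^1$ are unknotted. A further fixed, compactly supported isotopy at each junction therefore makes the straightened line there a $C^1$-small graph over the geodesic with the same ideal endpoints. For large $n$, all these isotopies may be performed $w$-equivariantly, and they turn $L_n$ into a $C^1$-small graph over $A_w$. So $L_n$ covers a Legendrian core.

Finally, push the graph onto $A_w$. Each junction contributes a bounded amount to the twisting. Along a stretch, parallel transport differs from parallel transport along $A_w$ by a bounded amount, because the distance between them decays exponentially. This gives the stated twisting.

\smallskip
\textit{Step 3: The element $w$ is primitive for large $n$.} Suppose that $w=b^m$ with $m\geq1$, so that $b$ translates along $A_w$. Apart from gaps of bounded length, $A_w$ is covered by intervals of length $n\ell(a)-O(1)$, one for each stretch. Each interval lies within distance $1$ of a translate of $A$. The forward stretches follow the lines $w^kuA$ in the positive direction, and the backward stretches follow the lines $w^kA$ in the negative direction.

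Let $I$ be the interval following $uA$. Then $bI$ follows $buA$ in the positive direction, and it overlaps one of our intervals in a length at least $n\ell(a)/2-O(1)$. By (H), that interval follows $buA$ as well, and by comparing directions we see that it is a forward one. Thus $buA=w^kuA$ for some $k$. The element $w^{-k}b$ preserves both $uA$ and $A_w$. These lines are distinct, since $A_w$ also follows $A$ for a long distance. Hence $b=w^k$ and $m=1$.

\smallskip
\textit{Step 4: Inserting $\Lambda$.} Fix a large constant $R_0$, and let $n$ be the least integer with $n\ell(a)\geq R+R_0$. By (\ref{eq:len}) and Lemma~\ref{lem:balls}(1), the translates $w^kB(p,R)$ are pairwise disjoint. Moreover, $L_n$ agrees with $\Lambda^0$ in $B(p,R)$, because the neighboring junctions are at distance $n\ell(a)-O(1)$ from $p$ along $A_w$. Replace $w^k\Lambda^0$ by $w^k\Lambda$ in each ball $w^kB(p,R)$. The new line covers a Legendrian core of $M_w$ with twisting $2n\tau+t(\Lambda,\Lambda^0)+O(1)$. Since $w$ is primitive, the definition of $\lambda$ and (\ref{eq:len}) give
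\[2n\tau+t(\Lambda,\Lambda^0)\leq2n\lambda\ell(a)+O(1).\]
By (\ref{eq:eps}), we conclude that $t(\Lambda,\Lambda^0)\leq2n\epsilon\ell(a)+O(1)=2\epsilon R+O(1)$.
\end{proof}

\subsection{Invariance of the order}

We can now combine the two lemmas with Proposition~\ref{prop:ball}.

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Fix $o\in\HH$ and let $K=\max_{k\in F}d(o,ko)$. Choose $\epsilon>0$ with
\begin{equation}\label{eq:small}
2\epsilon|F|^2(2K+3)<1,
\end{equation}
and then choose $a$ and $L$ as in (\ref{eq:eps}). The subgroup $\langle a\rangle$ has infinitely many conjugates, and a nontrivial element lies in at most one of them. After conjugating $a$ and translating $L$, we may therefore assume that $g^{-1}h\notin\langle a\rangle$ for distinct $g,h\in F$. The lines $gL$, $g\in F$, are then distinct.

Take the balls of Lemma~\ref{lem:balls} for this $K$. Choose rays $r_g$ in the positive ends of the lines $gL$ so that $B(p,R)$ is adapted to them whenever $d(o,p)\leq K$ and $R$ is large. If $k$, $g$, and $kg$ lie in $F$, then $kr_g$ and $r_{kg}$ differ only in a compact segment. We take $R$ so large that all the balls considered contain these segments in their interiors.

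For distinct $g,h\in F$, fix a connection $\Lambda^0_{gh}$ from $r_g$ to $r_h$. Let $t_{gh}(R)$ be the maximum of $t(\Lambda,\Lambda^0_{gh})$ over the connections $\Lambda$ in $B(o,R)$. This is a nondecreasing, integer-valued function of $R$, and Lemma~\ref{lem:gain} gives
\[\sum_{g\neq h}t_{gh}(R)\leq2\epsilon|F|^2R+O(1).\]
By (\ref{eq:small}), the sum cannot increase on every interval of length $2K+3$. So there are arbitrarily large $R$ such that
\begin{equation}\label{eq:gap}
t_{gh}(R-K-1)=t_{gh}(R+K+2)\qquad\text{for all }g\neq h.
\end{equation}
Fix such an $R$. By Proposition~\ref{prop:ball}, there is a ball $C$ with
\[B(o,R+K+1)\subset C\subset B(o,R+K+2)\]
which carries a function $\theta$ on the phases of the rays $r_g$. For every $k\in F$, Lemma~\ref{lem:balls}(2) gives
\[B(o,R-K-1)\subset B(ko,R)\subset C.\]
In view of (\ref{eq:gap}), \textit{a connection which is maximal in $B(ko,R)$ is also maximal in $C$.}

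Fix a phase $\phi_0$ of the positive end of $L$. The map $x\mapsto x\phi_0$ is a bijection from the lifts of $g\in F$ to the phases of $r_g$. Define $\theta(x)=\theta(x\phi_0)$ for $x\in\widetilde F$. This function is injective and satisfies $\theta(\zeta x)=\theta(x)+2\pi$.

Suppose that $k,x,y,kx,ky\in\widetilde F$, and let $\bar k,g,h\in F$ be the images of $k,x,y$. If $g=h$, then $x$ and $y$ differ by a power of the central element $\zeta$, and invariance is clear. Otherwise, let $\Lambda$ be a maximal connection from $r_g$ to $r_h$ in $B(o,R)$. Then $\bar k\Lambda$ is a maximal connection from $r_{\bar kg}$ to $r_{\bar kh}$ in $\bar kB(o,R)=B(\bar ko,R)$. Both connections are therefore maximal in $C$. For each integer $n$ we have
\[y\phi_0=\zeta^n\Lambda(x\phi_0)\quad\Longleftrightarrow\quad ky\phi_0=\zeta^n(\bar k\Lambda)(kx\phi_0).\]
By (\ref{eq:order}), it follows that $\theta(x)<\theta(y)$ if and only if $\theta(kx)<\theta(ky)$.
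\end{proof}

\section{Symplectic cylinders}\label{sec:cyl}

In this section we prove Theorem~\ref{thm:cyl} and the corollaries. The idea is that a Legendrian core at one end of a symplectic cylinder bounds the twisting of every Legendrian core at the other end. We begin by producing cores of controlled twisting.

\begin{lemma}\label{lem:approx}
Let $\eta$ be a cooriented contact structure on $M$, positive or negative. There is a constant $C$ such that every $M_g$ has an $\eta$-Legendrian core $\Lambda$ with $|\tw(\Lambda)|\leq C\ell(g)$.
\end{lemma}

\begin{proof}
Only finitely many conjugacy classes have $\ell(g)<3$, so we may ignore them. Choose a finite subset of $M$ which comes within $1/100$ of every point, and call the points of its preimage in $\HH$ vertices. An edge is an oriented geodesic segment between vertices, with length between $1/2$ and $3$. There are finitely many $G$-orbits of edges, and finitely many orbits of pairs of consecutive edges.

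Deform each edge slightly near its midpoint, $G$-equivariantly, so that it contains a short Legendrian segment. Consider two consecutive edges which turn by less than $\pi/4$ at their common vertex, and the arc along them between the two Legendrian segments. Choose a Legendrian arc which extends these segments smoothly and is isotopic to the given arc, relative to its ends, in a thin neighborhood. We make these choices equivariantly too.

Divide the closed geodesic of $M_g$ into pieces of length between $1$ and $2$, and move each division point to a nearby vertex. The resulting polygon is a graph of small slope over the geodesic, and it has at most $\ell(g)$ edges. The Legendrian pieces chosen above fit together along it to form a Legendrian core. Up to the action of $G$ there are only finitely many pieces, and each lies along a segment of the geodesic of bounded length. Each therefore contributes a uniformly bounded amount to the twisting.
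\end{proof}

The next argument adapts the handle attachment proof of the slice Bennequin inequality \cite{LM98}.

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
First suppose that $\xi$ is cylindrical. Let $\eta$ be the contact structure on $M\times\{0\}$; it is negative with respect to the orientation of $M$. The symplectic form lifts to $M'\times[0,1]$ for every finite cover $M'$ of $M$. The lift of $\xi$ to $M'$ is therefore a boundary component of a weak filling, and so it is tight \cite{ET98}. Since $G$ is residually finite, an overtwisted disc in $\HH$ would embed in some $M'$. Hence $\xi$ is universally tight.

Let $\Lambda_+$ be a $\xi$-Legendrian core of $M_g$, and let $\Lambda_-$ be an $\eta$-Legendrian core given by Lemma~\ref{lem:approx}. Choose a compact solid torus in $M_g$ containing isotopies from both knots to the closed geodesic. Cyclic subgroups of $G$ are separable \cite{Ha01}, so this solid torus embeds in a finite cover $M'$ of $M$ \cite{Sc78}.

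Attach Weinstein handles to $M'\times[0,1]$ along $\Lambda_+\times\{1\}$ and $\Lambda_-\times\{0\}$. The result is again a weak filling of its boundary \cite[Chapter 6]{Ge08}. By capping both boundary components, it embeds in a closed symplectic manifold $X$ with $b_2^+(X)>1$ \cite{El04, Et04}.

The cores of the two handles and the trace of an isotopy from $\Lambda_-$ to $\Lambda_+$ form a smoothly embedded sphere $S\subset X$. Each handle is attached with framing one less than the contact framing, measured in the boundary orientation. That orientation is opposite to the orientation of $M'$ at the lower end. Therefore
\[S\cdot S=\big(\tw(\Lambda_+)-1\big)+\big(-\tw(\Lambda_-)-1\big).\]
The manifold $X$ has a nonzero Seiberg--Witten invariant \cite{Ta94}, so it contains no embedded sphere of positive square \cite{FS95}. It follows that
\[\tw(\Lambda_+)\leq\tw(\Lambda_-)+2\leq C\ell(g)+2.\]
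The lengths $\ell(g)$ are bounded away from zero, so $\xi$ has linear twisting.

Now suppose only that the lift of $\xi$ to a finite cover is cylindrical, and let $G'\subset G$ be the corresponding subgroup. Universal tightness follows from the first case. Every $g\neq1$ has a positive power $g^m$ in $G'$. A Legendrian core of $M_g$ lifts to a Legendrian core of $M_{g^m}$, and both twisting and length are multiplied by $m$. So the linear bound for $G'$ holds for $G$ with the same constant. The last assertion now follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LO}]
The contact structure on $M\times\{1\}$ is cylindrical, so Theorem~\ref{thm:cyl} gives a faithful action on the circle with Euler class $e(\xi)$. If this class vanishes, the action lifts to a faithful orientation-preserving action on $\R$, and $G$ is left-orderable \cite{Gh01}. For an integer homology sphere, $H^2(M;\Z)=0$.
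\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:virt}]
The positive and negative approximations of a cooriented taut foliation are the two ends of a symplectic cylinder \cite{ET98, Bo16, KR17}. Thus $\xi$ is virtually cylindrical, and Theorem~\ref{thm:cyl} applies. The statement about the Weeks manifold follows because its fundamental group does not act faithfully on the circle \cite{CD03}.
\end{proof}

\begin{thebibliography}{BGW13}

\bibitem[Bo16]{Bo16} \textsc{J. Bowden}, Approximating $C^0$-foliations by contact structures, \textit{Geom. Funct. Anal.} \textbf{26} (2016), 1255--1296.

\bibitem[BGW13]{BGW13} \textsc{S. Boyer, C. McA. Gordon, and L. Watson}, On L-spaces and left-orderable fundamental groups, \textit{Math. Ann.} \textbf{356} (2013), 1213--1245.

\bibitem[BH19]{BH19} \textsc{S. Boyer and Y. Hu}, Taut foliations in branched cyclic covers and left-orderable groups, \textit{Trans. Amer. Math. Soc.} \textbf{372} (2019), 7921--7957.

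\bibitem[Ca04]{Ca04} \textsc{D. Calegari}, Circular groups, planar groups, and the Euler class, \textit{Geom. Topol. Monogr.} \textbf{7} (2004), 431--491.

\bibitem[Ca06]{Ca06} \textsc{D. Calegari}, Universal circles for quasigeodesic flows, \textit{Geom. Topol.} \textbf{10} (2006), 2271--2298.

\bibitem[CD03]{CD03} \textsc{D. Calegari and N. Dunfield}, Laminations and groups of homeomorphisms of the circle, \textit{Invent. Math.} \textbf{152} (2003), 149--204.

\bibitem[DKL18]{DKL} \textsc{S. Durst, M. Kegel, and J. E. Licata}, Rotation numbers and the Euler class in open books, arXiv:1812.05886.

\bibitem[El92]{El92} \textsc{Y. Eliashberg}, Contact $3$-manifolds twenty years since J. Martinet's work, \textit{Ann. Inst. Fourier} \textbf{42} (1992), 165--192.

\bibitem[El04]{El04} \textsc{Y. Eliashberg}, A few remarks about symplectic filling, \textit{Geom. Topol.} \textbf{8} (2004), 277--293.

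\bibitem[ET98]{ET98} \textsc{Y. Eliashberg and W. Thurston}, \textit{Confoliations}, Univ. Lecture Ser. \textbf{13} (Amer. Math. Soc., 1998).

\bibitem[Et04]{Et04} \textsc{J. Etnyre}, On symplectic fillings, \textit{Algebr. Geom. Topol.} \textbf{4} (2004), 73--80.

\bibitem[FS95]{FS95} \textsc{R. Fintushel and R. Stern}, Immersed spheres in $4$-manifolds and the immersed Thom conjecture, \textit{Turkish J. Math.} \textbf{19} (1995), 145--157.

\bibitem[Ge08]{Ge08} \textsc{H. Geiges}, \textit{An Introduction to Contact Topology}, Cambridge Stud. Adv. Math. \textbf{109} (Cambridge University Press, 2008).

\bibitem[Gh01]{Gh01} \textsc{\'E. Ghys}, Groups acting on the circle, \textit{Enseign. Math.} \textbf{47} (2001), 329--407.

\bibitem[Gi91]{Gi91} \textsc{E. Giroux}, Convexit\'e en topologie de contact, \textit{Comment. Math. Helv.} \textbf{66} (1991), 637--677.

\bibitem[Ha01]{Ha01} \textsc{E. Hamilton}, Abelian subgroup separability of Haken $3$-manifolds and closed hyperbolic $n$-orbifolds, \textit{Proc. London Math. Soc.} \textbf{83} (2001), 626--646.

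\bibitem[KR17]{KR17} \textsc{W. Kazez and R. Roberts}, $C^0$ approximations of foliations, \textit{Geom. Topol.} \textbf{21} (2017), 3601--3657.

\bibitem[LM98]{LM98} \textsc{P. Lisca and G. Mati\'c}, Stein $4$-manifolds with boundary and contact structures, \textit{Topology Appl.} \textbf{88} (1998), 55--66.

\bibitem[Mas24]{Ma24} \textsc{T. Massoni}, Taut foliations and contact pairs in dimension three, preprint (2024).

\bibitem[Mat10]{Ma10} \textsc{D. Mathews}, Chord diagrams, contact-topological quantum field theory and contact categories, \textit{Algebr. Geom. Topol.} \textbf{10} (2010), 2091--2189.

\bibitem[OS04]{OS04} \textsc{P. Ozsv\'ath and Z. Szab\'o}, Holomorphic disks and genus bounds, \textit{Geom. Topol.} \textbf{8} (2004), 311--334.

\bibitem[Sc78]{Sc78} \textsc{P. Scott}, Subgroups of surface groups are almost geometric, \textit{J. London Math. Soc.} \textbf{17} (1978), 555--565.

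\bibitem[St08]{St08} \textsc{A. Stipsicz}, Tight contact structures on the Weeks manifold, in: \textit{Proceedings of G\"okova Geometry-Topology Conference 2007} (2008), 82--89.

\bibitem[Ta94]{Ta94} \textsc{C. Taubes}, The Seiberg--Witten invariants and symplectic forms, \textit{Math. Res. Lett.} \textbf{1} (1994), 809--822.

\bibitem[Ya26]{Ya26} \textsc{M. Yazdi}, Thurston norm and the Euler class, arXiv:2604.08096.

\end{thebibliography}
\end{document}
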